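\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hmargin=30mm,vmargin=27mm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbf F}
\newcommand{\NN}{\mathbf N}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\bd}{\partial}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cj}[2]{{}^{#1}\!#2}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\con}{con}

\begin{document}
\title{Boundary-Moufang trees are Bruhat--Tits trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a closed automorphism group of a thick locally finite tree, doubly transitive on the ends. We prove that the contraction group of a hyperbolic element is closed if and only if the monolith of $G$ is a rank one simple algebraic group over a local field. It is enough that an end stabiliser has a non-trivial closed normal subgroup acting freely on the other ends. In particular, every Moufang set with closed root groups at infinity of a locally finite tree is algebraic. This was previously known for torsion-free and for abelian root groups.
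\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $T$ be a locally finite tree. We assume that $T$ is thick, that is, all valencies are at least~$3$; vertices of valency~$2$ can always be suppressed. Call a subgroup $G\le\Aut(T)$ \textbf{boundary-transitive} if it is closed, non-compact and transitive on the set of ends $\bd T$. By work of Burger and Mozes \cite{BM}, such a group is doubly transitive on $\bd T$, and the intersection $G^{(\infty)}$ of its non-trivial closed normal subgroups, called its \textbf{monolith}, is topologically simple. Rank one simple algebraic groups over local fields are examples, but many other examples are non-linear. We give an intrinsic description of the algebraic ones, valid in all characteristics.

\subsection{Linearity criteria}

The \textbf{contraction group} of $\alpha\in G$ is
\[
\con(\alpha)=\{g\in G\mid \alpha^ng\alpha^{-n}\to1\text{ as }n\to\infty\}.
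\]
Let $\alpha$ be hyperbolic. Caprace and De Medts \cite[Theorem~B]{CDM} proved that $G^{(\infty)}$ is algebraic if $\con(\alpha)$ is closed and \emph{torsion-free}. Caprace and Gr\"uninger \cite{CG} reached the same conclusion if $\con(\alpha)$ is \emph{abelian}. Neither result covers, for instance, the groups $\mathrm{SU}_3$ in positive characteristic. Our main theorem shows that closedness alone suffices, and that even closedness follows from a much weaker condition.

\begin{thmintro}\label{thm:main}
Let $G\le\Aut(T)$ be boundary-transitive, and let $\alpha\in G$ be hyperbolic with repelling end $\xi$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $G_\xi$ has a non-trivial closed normal subgroup acting freely on $\bd T\setminus\{\xi\}$.
\item $\con(\alpha)$ has non-trivial centre.
\item $\con(\alpha)$ is closed.
\item There are a non-Archimedean local field $k$ and an absolutely simple, simply connected $k$-group $\mathbf G$ of $k$-rank one such that $G^{(\infty)}$ is topologically isomorphic to $\mathbf G(k)/Z(\mathbf G(k))$, and $T$ is equivariantly isomorphic to the Bruhat--Tits tree of $\mathbf G(k)$.
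\end{enumerate}
\end{thmintro}

Condition (ii) holds when $[G_\xi,G_\xi]$ is nilpotent, since $\con(\alpha)$ lies in the closure of that group. Metabelian stabilisers were treated in \cite[Theorem~A]{CDM}. We do not decide whether solubility of $G_\xi$ is enough.

\subsection{Moufang sets at infinity}

Following \cite{CDM}, a closed group $G\le\Aut(T)$ is \textbf{boundary-Moufang} if it has a conjugacy class $(U_\xi)_{\xi\in\bd T}$ of closed subgroups, the \textbf{root groups}, such that $U_\xi$ is normal in $G_\xi$ and sharply transitive on $\bd T\setminus\{\xi\}$. Theorem~\ref{thm:main} completes the classification of these groups, which was carried out in \cite{CDM} for torsion-free root groups and in \cite{CG} for abelian ones.

\begin{corintro}\label{cor:Moufang}
A boundary-transitive group is boundary-Moufang if and only if it satisfies the conditions of Theorem~\ref{thm:main}. In that case the root groups are the contraction groups of the hyperbolic elements, and they generate $G^{(\infty)}$ as an abstract group.
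\end{corintro}

Thus the converse of \cite[Theorem~C]{CDM} holds and the little projective group is always closed. Both points were left open there. We also obtain \cite[Conjecture~6.1]{CDM}.

\begin{corintro}\label{cor:Hua}
In a boundary-transitive group, the stabiliser of two distinct ends is never discrete.
\end{corintro}

\subsection{General locally compact groups}

The next statement extends \cite[Corollary~D]{CDM} and its abelian counterpart in \cite{CG}.

\begin{corintro}\label{cor:lc}
Let $G$ be a unimodular locally compact group with no non-trivial compact normal subgroup. Let $\alpha\in G$ be such that $\overline{\langle\alpha,\con(\alpha)\rangle}$ is cocompact. If $\con(\alpha)$ is non-trivial, and is either closed or nilpotent, then $G$ is an almost connected rank one simple Lie group or a tree automorphism group as in Theorem~\ref{thm:main}\textup{(iv)}.
\end{corintro}

\subsection{Method and sources}

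The first step is to show that the logarithm of the index of the pointwise stabiliser of a ball grows linearly with the radius. This gives closedness of contraction groups. It also gives, by counting, a number of estimates that hold for most radii. They let us differentiate the action of the centre of a root group. We do not need to know that this centre defines a sub-Moufang set. Instead we show that a minimal invariant subgroup of it is a quadratic Jordan division algebra. The theorem of Caprace and Gr\"uninger \cite{CG}, applied to that algebra, provides a local field, over which we construct a linear representation of $G^{(\infty)}$. A theorem of Caprace and Stulemeijer \cite{CS} finishes the proof.

We also rely on the theory of contraction groups of Baumgartner--Willis \cite{BW} and Gl\"ockner--Willis \cite{GW1,GW2}. The use of elements with bounded conjugacy class is related to the approach of \cite{GW2}, and Section~\ref{sec:cong} is a substitute for the factorisation of Willis's tidy subgroups. The idea that two opposite extreme root groups carry a Jordan structure is classical for Lie algebras and algebraic groups, see \cite{Loos}.

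\section{From free normal subgroups to closed contraction groups}

\subsection{Set-up}\label{ss:setup}

We write $\cj gx=gxg\inv$ and $[g,x]=\cj gx\,x\inv$. The following facts will be used.
\begin{enumerate}[\rm(F1)]
\item The monolith of a boundary-transitive group is non-discrete, compactly generated and topologically simple, and each of its vertex stabilisers is transitive on $\bd T$ \cite[Lemma~3.1.1, Proposition~3.1.2]{BM}, \cite[Theorem~2.2]{CDM}. Hence it preserves the two vertex types, and is transitive on the parametrised lines whose origin has a given type.
\item For $\alpha$ hyperbolic, $\con(\alpha)$ depends only on the repelling end $\xi$, is normal in $G_\xi$ and is transitive on $\bd T\setminus\{\xi\}$. If it is closed, its conjugates form the unique system of root groups in $G$ \cite[Lemma~2.3, Proposition~2.5, Theorem~C]{CDM}.
\item Let $\alpha$ be an automorphism of a second countable totally disconnected locally compact group, and let $B$ consist of the elements of $\con(\alpha)$ with bounded $\langle\alpha\rangle$-orbit. Then $B\le\overline{\con(\alpha\inv)}$, and $\con(\alpha)$ is closed if and only if $B=1$. If the group is compact and $B=1$, then it has arbitrarily small $\alpha$-stable open subgroups \cite[\S3.4]{BW}, \cite[\S\S3--4]{Wi}.
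\end{enumerate}

Fix a line $\ell=(x_n)_{n\in\ZZ}$. Name its ends so that $x_n\to0$ as $n\to+\infty$ and $x_n\to\infty$ as $n\to-\infty$. Choose $\alpha\in G^{(\infty)}$ with $\alpha.x_n=x_{n+2}$. The \textbf{level} of a vertex is its Busemann height with respect to $\infty$, normalised so that $x_n$ has level $n$.

Assume that $Y\ne1$ is a closed normal subgroup of $G_\infty$ acting freely on $\bd T\setminus\{\infty\}$, and put $Y_n=Y\cap G_{x_n}$. No element of $Y$ is hyperbolic, so $Y=\bigcup Y_n$. Also $\bigcap Y_n=1$ and $\cj\alpha{Y_n}=Y_{n+2}$. Thus $Y\le\con(\alpha)$. Moreover $\con(\alpha)\le G^{(\infty)}$, because $g=\lim\,[g,\alpha^n]$ for $g\in\con(\alpha)$. \emph{Until the end of \S\ref{ss:rep} we may and do assume that $G=G^{(\infty)}$.}

Let $N$ be the stabiliser of $\ell$, and $H=G_{0,\infty}=H_c\rtimes\langle\alpha\rangle$, where $H_c$ fixes $\ell$ pointwise. For $m\ge0$ let $K_m$ be the pointwise stabiliser of the ball of radius $2m$ about $x_0$, and put $K_m(l)=\cj{\alpha^l}{K_m}$. Note that $\cj f{K_m}\le K_{m-i}$ if $d(x_0,f.x_0)\le2i\le 2m$. The letter $C$ denotes constants depending only on $G$ and on fixed choices; its value may change from line to line.

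A function $f\colon\NN\to\NN\cup\{\infty\}$ is called \textbf{tight} if the upper density of $\{m\mid f(m)>D\}$ tends to $0$ as $D\to\infty$. If $f$ and $g$ are tight, so are $f+g$ and $m\mapsto g(m-f(m))$. The latter may be undefined on a set of density zero, which is harmless.

\subsection{Elements fixing a horoball}

Part (i) of the next lemma is contained in \cite[Proposition~3.1]{GW1}.

\begin{lem}\label{lem:horo}
\begin{enumerate}[\rm(i)]
\item If $S\le Y$ is compact and $\cj\alpha S\le S$, then $\widehat S=\bigcup_{k\in\ZZ}\cj{\alpha^k}S$ is closed and $S$ is open in $\widehat S$.
\item Some element of $Y\setminus Y_2$ fixes all vertices of level at most $0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume $S\le Y_0$. The groups $S^k=Y_0\cap\cj{\alpha^{-k}}S$ increase to $S^\infty=Y_0\cap\widehat S$. Choose $k$ with $S^k.x_2=S^\infty.x_2$. Then $S^\infty=S^k\cdot\cj\alpha{S^\infty}$. Iterating gives $S^\infty\subset S^kY_{2j}$ for all $j$, so $S^\infty=S^k$. Hence $\widehat S\cap Y_0$ is compact and $\widehat S\cap Y_{2k}\le S$.

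(ii) For $n\ge0$ let $S_n$ be the pointwise stabiliser in $Y$ of the finite set $G_{\infty,x_0}.x_n$. It is open in $Y$, hence non-trivial. If $S_n$ fixed $x_{n+2}$, it would fix $G_{\infty,x_0}.x_{n+2}$. Then $S_n\le\cj\alpha{S_n}$, forcing $S_n=1$. So for each $n$ some element of $Y_0\setminus Y_2$ fixes $G_{\infty,x_{-2n}}.x_0$ pointwise. Take an accumulation point.
\end{proof}

Let $S\le Y$ be the pointwise stabiliser of the vertices of level at most $0$. We replace $Y$ by $\widehat S$, which is again non-trivial, closed and normal in $G_\infty$. There is now an integer $a\ge0$ with the following property.
\begin{equation}\label{eq:horo}
\text{If $y\in Y$ fixes a vertex of level $n+a$, it fixes all vertices of level $\le n$.}
\end{equation}
In particular $Y_{2m+a}\le Y\cap K_m\le Y_{2m}$. We write $Y_\xi$ for the conjugate of $Y$ attached to $\xi\in\bd T$.

\subsection{Growth of the congruence subgroups}

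\begin{lem}\label{lem:orbits}
The number $\omega(m)$ of $K_m$-orbits on $\bd T$ is at most $C^m$.
\end{lem}

\begin{proof}
Let $q$ be the maximal valency, and let $\lambda_x$ be the $G_x$-invariant probability measure on $\bd T$. By Lemma~\ref{lem:horo}(ii) there is $c\in Y\cap K_m$ such that the line $(0,c.0)$ leaves $\ell$ at $x_n$, where $n\in\{2m,2m+1\}$. The orbit $K_m.0$ is invariant under $G_{0,x_0}$, so it contains $G_{0,x_0}c.0$. The group $G_{0,x_n}$ contains $G_{0,x_0}$ with index at most $q^n$, and its orbit through $c.0$ has $\lambda_{x_n}$-measure at least $2/3$. Since $\lambda_{x_0}\ge q^{-n}\lambda_{x_n}$, we get $\lambda_{x_0}(K_m.0)\ge\frac23q^{-2n}$. All $K_m$-orbits have the same measure.
\end{proof}

\begin{prop}\label{prop:growth}
We have $[K_0:K_m]\le C^m$. In particular $m\mapsto[K_m:K_{m+L}]$ is tight for each $L$, and is at most $C^L$ for infinitely many $m$.
\end{prop}

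\begin{proof}
The groups $Y_\xi$ generate a dense subgroup of $G$. So there is a finite set $F\subset\bigcup Y_\xi$ such that every vertex at distance $2$ from $x_0$ has the form $f.x_0$ with $f\in\langle F\rangle$. Choose $s$ large compared with these finitely many words $f$. Suppose that $g\in K_m$ satisfies $\cj gz\in zK_{m+s}$ for all $z\in F$. Then $\cj gf\in fK_m$ for each of our words, so $g\in\cj f{K_m}$, and hence $g\in K_{m+1}$. Therefore
\[
[K_m:K_{m+1}]\le\prod_{z\in F}\#\{\cj gz\,K_{m+s}\mid g\in K_m\}.
\]
Fix $z\in F\cap Y_\xi$, and let $s'\ge s$ be large compared with $z$. For $m\ge s'$, write $g\in K_m$ as $g=tkp$, where $k\in K_{m+s'}$, $p\in K_m\cap G_\xi$, and $t$ runs through $\omega(m+s')/\omega(m)$ representatives. We have $\cj pz=zz'$ with $z'\in Y_\xi\cap K_{m-s'}$, and $\cj gz\in\cj t{(zz')}K_{m+s}$. By \eqref{eq:horo} there are at most $C$ possibilities for $z'K_{m+s}$. Thus
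\[
[K_m:K_{m+1}]\le C\bigl(\omega(m+s')/\omega(m)\bigr)^{|F|}.
\]
Multiply these inequalities and apply Lemma~\ref{lem:orbits}. The last assertions follow by averaging logarithms.
\end{proof}

\begin{lem}\label{lem:partition}
For each $D$ there is $J$ such that $K_J.\xi\subset\Lambda.\xi$ for every end $\xi$ and every normal subgroup $\Lambda$ of index at most $D$ in $K_0$.
\end{lem}

\begin{proof}
Fix $D+1$ ends. Two of them, say $\xi$ and $\eta$, lie in one $\Lambda$-orbit. This orbit contains the open set $(K_0)_\xi.\eta$. So it contains $K_J.\eta$ for some $J$ depending only on the chosen ends. Now use the transitivity of $K_0$ on $\bd T$.
\end{proof}

\subsection{The contraction group is closed}

\begin{lem}\label{lem:central}
The group $\con(\alpha)$ centralises $Y$.
\end{lem}

\begin{proof}
Let $g\in\con(\alpha)$, $c\in Y$ and $L\ge1$. We may assume that $c$ fixes all vertices of level at most $0$. Put $g_m=\cj{\alpha^m}g$ and $c_m=\cj{\alpha^m}c\in K_m$. It suffices to find $m$ with $[g_m,c_m]\in K_{m+L}$, because then $[g,c]\in Y_{2L}$.

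Let $\Lambda_{m,L}$ be the centraliser of $K_m/K_{m+L}$ in $K_0$. Its index is a tight function of $m$. By Lemma~\ref{lem:partition} there is an end $\xi\ne\infty$ lying in $\Lambda_{m,L}.\infty$ for a set of $m$ of lower density $>1/2$. Let $d$ be the length of $[x_0,\xi)\cap[x_0,\infty)$, and put $L'=L+d+a$. Likewise there is $J$ with $K_J.\xi\subset\Lambda_{m,L'}.\xi$ for a set of $m$ of lower density $>1/2$. Take $m$ in both sets, so large that $g_m\in K_J\cap K_{L'}(-m)$.

There is $c'\in Y_\xi\cap K_m$ congruent to $c_m$ modulo $K_{m+L}$. Since $g_m\in\Lambda_{m,L'}(K_0)_\xi$, the element $\cj{g_m}{c'}$ is congruent modulo $K_{m+L'}$ to some $c''\in Y_\xi$. Now $c'$ preserves the ball of radius $2L'$ about $x_{-2m}$, and $g_m$ fixes that ball pointwise. Hence $c'$ and $c''$ agree on $x_{-2(m+L')}$. The height of this vertex with respect to $\xi$ exceeds that of $x_0$ by $2(m+L')-2d$. So $c'\equiv c''$ modulo $K_{m+L}$ by \eqref{eq:horo}, as required.
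\end{proof}

\begin{prop}\label{prop:closed}
The group $\con(\alpha)$ is closed.
\end{prop}

\begin{proof}
By (F3) it suffices to show that any $h\in\con(\alpha)\cap H$ is trivial. Such an element also lies in $\overline{\con(\alpha\inv)}$. By Lemma~\ref{lem:central} it centralises $Y$ and $Y'=\cj\tau Y$, where $\tau\in N\setminus H$.

We have $Y_n\ne Y_{n+1}$ for all $n$ of some parity. Fix such an $n$. The group $Y_n$ is normal in $G_{\infty,x_n}$, so its orbits on the neighbours of $x_n$ other than $x_{n-1}$ all have the same size $s>1$. By reflection, $Y'\cap G_{x_n}$ has orbits of size $s$ on the neighbours other than $x_{n+1}$. The orbit of $x_{n-1}$ under the group that these two generate has size $\equiv1\pmod s$, so it contains $x_{n+1}$. Hence the radius of the largest ball about $x_{n+1}$ fixed by $h$ is the same for all these $n$. As $h\in\con(\alpha)$, this radius is infinite.
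\end{proof}

\section{Structure of the root groups}

\subsection{Notation}

By (F2), the group $G$ is boundary-Moufang with root groups $U^+=\con(\alpha)$ at $\infty$ and $U^-=\con(\alpha\inv)$ at $0$. From now on the preceding results are applied with $Y\le U^+$, and Lemma~\ref{lem:horo}(i) with $U^+$ itself. Put
\[
U^\pm_n=U^\pm\cap G_{x_{\pm n}},\qquad v(u)=\sup\{n\mid u\in U^\pm_n\},\qquad |u|=2^{-v(u)}.
\]
Statements about one sign hold for the other by reflection. The product map is a homeomorphism from $U^+\times H\times U^-$ onto the dense open set $\{g\mid g.0\neq\infty\}$.

For $1\ne u\in U^\pm$ there are unique $u',u''\in U^\mp$ such that $\mu_u=u'uu''$ swaps $0$ and $\infty$. The map $u\mapsto\mu_u$ is continuous, $\mu_u$ fixes $x_{\pm v(u)}$, and $v(u')=v(u'')=-v(u)$; see \cite[\S3]{CDM}. By uniqueness, $\mu_{u\inv}=\mu_u\inv$, and $\mu$ commutes with conjugation by $N$.

By (F3), $H_c$ has arbitrarily small $\alpha$-stable open subgroups. Each of them has finitely many conjugates in $N$. Therefore
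\begin{equation}\label{eq:equi}
\text{$H_c$ has arbitrarily small open subgroups that are normal in $N$.}
\end{equation}

\subsection{Root groups are nilpotent}

\begin{prop}\label{prop:nilp}
The group $U^+$ is nilpotent.
\end{prop}

\begin{proof}
Choose $D$ such that $[K_m:K_{m+1}]\le D$ for infinitely many $m$. We claim that there is $J$ with $[K_J,K_m]\le K_{m+1}$ for all those $m$.

By \eqref{eq:equi} and $G_0=HU^-$, there is $J'$ such that $K_{J'}\cap G_0$ fixes the $2$-neighbourhood of the ray $[x_0,0)$. By conjugation the same holds for every end. The centraliser $\Lambda$ of $K_m/K_{m+1}$ in $K_{J'}$ has bounded index in $K_0$; let $J\ge J'$ be given by Lemma~\ref{lem:partition}. Let $k\in K_J$ and $g\in K_m$, and let $y$ be the vertex at distance $2m+2$ on a ray $[x_0,\xi)$. Write $k=k_1p$ with $k_1\in\Lambda$ and $p\in K_{J'}\cap G_\xi$. Then $p$ fixes $y$ and $g.y$, so $k\inv gk.y=p\inv gp.y=g.y$. The claim follows.

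Let $R$ be the intersection of the closed lower central series of $U_0^+$, so that $R=\overline{[U_0^+,R]}$. Suppose $R\ne1$. As $l\to-\infty$, the largest $m$ with $R\le K_m(l)$ tends to infinity by steps of size at most one. So it takes one of the above values at some $l$ with $U_0^+\le K_J(l)$. The claim then gives $R\le K_{m+1}(l)$, a contradiction.

Hence $U_0^+$ is pronilpotent, and $U^+$ is a direct product of locally pro-$p$ contraction groups. There are finitely many factors, since $[U_0^+:U_2^+]$ is finite. Each of them is nilpotent by the main theorem of \cite{GW2}.
\end{proof}

Let $Z=Z^+$ be a minimal non-trivial closed $H$-invariant subgroup of the centre of $U^+$. It exists because the integer $[Z\cap U_0^+:Z\cap U_2^+]$ drops on passing to a proper such subgroup. Let $Z^-\le U^-$ be its image under $N\setminus H$. We write these groups additively when convenient, denote the action of $h\in H$ on them by $z\mapsto hz$, and put $Z^\pm_n=Z^\pm\cap U^\pm_n$. An element $z\in Z$ fixes exactly the vertices of level at most $v(z)$. In particular $Z^\pm_{2m}\le K_m$. After shifting the labelling of $\ell$ if necessary, we assume that $v$ takes every even value on $Z^\pm$.

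\subsection{A counting principle}

Consider subgroups $\Gamma(l,r)\le G$, for $l\in\ZZ$ and $r\ge0$, which decrease with $r$. Assume that for some $b\ge1$ one element of $G$ conjugates every $\Gamma(l,r)$ onto $\Gamma(l+b,r)$. Assume also that the groups $V_r^n=\bigcap_{0\le l\le n}\Gamma(l,r)$ satisfy $[V_0^n:V_r^n]\le C^{r+n}$. An \textbf{$n$-ledge of height $r$} at position $l$ is an element $g$ such that
\[
g\in\Gamma(j,r)\ \text{ for }|j-l|\le n,\qquad g\in\Gamma(j,r+1)\ \text{ for }l-n\le j<l,\qquad g\notin\Gamma(l,r+1).
\]
Let $\kappa(r)$ be the supremum of the $n$ for which such a ledge exists.

\begin{lem}\label{lem:ledge}
The set $\{r\mid\kappa(r)\ge n\}$ has upper density $O(1/n)$. In particular $\kappa$ is tight.
\end{lem}

\begin{proof}
If $\kappa(r)\ge n$, there are ledges at $\lfloor n/b\rfloor$ or more positions in $[0,n]$. Each gives a strict inclusion in the chain of subgroups $V_r^n\cap\bigcap_{0\le j<l}\Gamma(j,r+1)$, where $0\le l\le n+1$. So $[V_r^n:V_{r+1}^n]\ge2^{\lfloor n/b\rfloor}$. Now multiply over $r<R$ and let $R\to\infty$.
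\end{proof}

\subsection{Rates of contraction}

\begin{prop}\label{prop:rates}
\begin{enumerate}[\rm(i)]
\item There is a tight function $\beta$ such that $U^-\cap K_m\le K_{m-\beta(m)}(l)$ for all $l\ge0$.
\item For each $L$ there is a tight function $\beta_L$ such that $U^-\cap K_m\le K_{m+L}(l)$ for all $l\ge\beta_L(m)$.
\item There is $\sigma\in(0,1]$ such that each $w\in U^-$ fixes the ball of radius $\sigma(v(w)+i)-C$ about $x_i$, for all $i\ge-v(w)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:growth}, Lemma~\ref{lem:ledge} applies to $\Gamma(l,r)=K_r(l)$. By (F1), a ledge along any line, in either direction, can be moved to $\ell$. For $w\in U^-\cap K_m$ and $l\ge0$, let $d(l)$ be the largest $r$ with $w\in K_r(l)$. Then $|d(l+1)-d(l)|\le1$ and $d(l)\to\infty$.

(i) Put $r=m-n$, and suppose that $d(l)\le r$ for some $l\ge0$. For the least such $l$ we have $d(l)=r$ and $l\ge n$. Pick $c\in Z^-$ with $v(c)=-2l$. The segment $[x_{2l-2n},x_{2l}]$ and its image under $c$ together form a geodesic. As $w$ commutes with $c$, it is an $n$-ledge of height $r$ along this geodesic. Thus $\beta(m)\le n$ whenever $\kappa(m-n)<n$, and Lemma~\ref{lem:ledge} shows that $\beta$ is tight.

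(ii) If $d\ge r$ on $[l,\infty)$, then $d>r$ on $[l+\kappa(r)+1,\infty)$. Otherwise the last position where $d=r$ would give too long a ledge, in the reverse direction. So we may take $\beta_L(m)=\sum_{r=m-\beta(m)}^{m+L}(\kappa(r)+1)$, which is tight.

(iii) Let $W=U^-\cap\bigcap_{l\ge0}K_m(l)$. For large $m$, tightness of $\beta$ gives $m'\le2m$ with $m'-\beta(m')\ge m$. Hence $W\ge U^-\cap K_{2m}$ and $[U_0^-:W]\le C^m$. The open subgroup $W$ is normal in $U_0^-$, and $\cj{\alpha\inv}W\le W$. So if two consecutive terms of the chain $(U^-_{2j}W)_{j\ge0}$ coincide, then all later terms coincide with them, and thus with $W$. It follows that $U^-_{Cm}\le K_m$. Now conjugate by powers of $\alpha$.
\end{proof}

\subsection{Displacement of central elements}

For $1\ne u\in U^\pm$ define an isomorphism
\[
Q(u)\colon Z^\mp\to Z^\pm,\qquad c\mapsto\mu_u\inv c\mu_u,
\]
and put $Q(1)=0$. Then $|Q(u)c|=|u|^2|c|$. From the properties of $\mu$ we get
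\begin{equation}\label{eq:Q}
Q(\cj hu)=hQ(u)h\inv,\qquad Q(Q(z)c)=Q(z)Q(c)Q(-z)
\end{equation}
for $h\in H$, $z\in Z^\pm$ and $c\in Z^\mp$. We give additive maps the norm $\|S\|=\sup|Sz|/|z|$. By \eqref{eq:equi}, $\|h-1\|\to0$ as $h\to1$ in $H$. Hence $Q$ is norm-continuous on $U^\pm$.

\begin{lem}\label{lem:disp}
Let $u\in U^+$ and $c\in Z^-$ with $s=v(u)+v(c)>0$. Then $cu.0=u\,(Q(u)c)\,e.0$ for some $e\in U^+$ with $v(e)\ge v(c)+2v(u)+\sigma s-C$.
\end{lem}

\begin{proof}
Assume $u\neq1$ and put $z=Q(u)c$. Since $c$ commutes with $u'$, we have $u\inv cu=u''zu''^{-1}$. Thus $u\inv cu.0=u''z.0$. As $v(u'')+v(z)=s$, Proposition~\ref{prop:rates}(iii) shows that $u''$ fixes the ball of radius $\sigma s-C$ about $x_{v(z)}$.
\end{proof}

Let $M_m$ be the additive group of maps $U_0^+\to Z$ generated by the maps $x\mapsto Q(y\inv x)c$, where $y\in U_0^+$ and $c\in Z^-_{2m}$.

\begin{lem}\label{lem:count}
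There is a constant $C$ such that, for each $L\ge1$ and infinitely many $m$, the reduction of $M_m$ modulo $Z_{2m+2L}$ has at most $C^L$ elements.
\end{lem}

\begin{proof}
To $f(x)=\sum_iQ(y_i\inv x)c_i$ associate $g=\prod_i\cj{y_i}{c_i}\in K_m$. If $m$ is large in terms of $L$, then $gx.0\in xf(x)U^+_{2m+2L}.0$ for all $x\in U_0^+$. This follows by induction on the number of factors from Lemma~\ref{lem:disp}, the centrality of $Z$, and the uniform continuity of $Q$ on $U_0^+$. So $gK_{m+L}$ determines $f$ modulo $Z_{2m+2L}$, and Proposition~\ref{prop:growth} applies.
\end{proof}

\section{Structure of the Hua subgroup}

Fix an open subgroup $A\le H\cap K_1$ that is normal in $N$. Then $(h-1)Z_n\subset Z_{n+1}$ for all $h\in A$ and $n\in\ZZ$.

\subsection{An adapted filtration}

\begin{lem}\label{lem:nondiscrete}
The group $A$ acts non-trivially on $Z$.
\end{lem}

\begin{proof}
Suppose not. By continuity and equivariance of $\mu$, there is $j$ such that $Q(y\inv x)=Q(x)$ whenever $v(y)\ge v(x)+j$. Let $n\ge j$ be even, and take $y\in Z$ and $c\in Z^-$ with $v(y)=n$ and $v(c)=2m$. The map $f(x)=Q(y\inv x)c-Q(x)c$ belongs to $M_m$, is supported in $U^+_{n-j}$, and satisfies $v(f(1))=2m+2n$. It has at least $2^{n-j}$ translates with disjoint supports. So for every $m$, the group $M_m$ has at least $2^{2^{n-j}}$ elements modulo $Z_{2m+2n+2}$. For large $n$ this contradicts Lemma~\ref{lem:count}.
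\end{proof}

A \textbf{lattice} is a non-zero compact $H_c$-invariant subgroup $S\le Z$ with $\alpha S\le S$. Lattices are open, by Lemma~\ref{lem:horo}(i) and the minimality of $Z$.

\begin{lem}\label{lem:filtration}
There are finitely many lattices up to the action of $\langle\alpha\rangle$. Moreover, there are lattices $Z^{(l)}$, $l\in\ZZ$, and integers $a,b\ge1$ such that $Z^{(l+1)}=\overline{[A,Z^{(l)}]}$ and $Z^{(l+b)}=\alpha^aZ^{(l)}$. With $\theta=2a/b$ we thus have
\begin{equation}\label{eq:compare}
Z_{\lceil\theta l+C\rceil}\le Z^{(l)}\le Z_{\lfloor\theta l-C\rfloor}.
\end{equation}
\end{lem}

\begin{proof}
For $z\in Z_0\setminus Z_2$, let $S(z)$ be the smallest lattice containing $z$. It contains some $Z_n$. If $z'\in z+Z_{n+2}$, then $Z_n\le S(z')+Z_{n+2}$, and applying $\alpha$ repeatedly gives $Z_n\le S(z')$. By compactness one $n$ works for all $z$. This proves the first assertion.

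By Lemma~\ref{lem:nondiscrete}, $S\mapsto\overline{[A,S]}$ maps lattices to lattices. It commutes with $\alpha$ and maps $Z_n$ into $Z_{n+1}$. So its orbit through $Z_0$ is eventually periodic up to a positive power of $\alpha$. Extend the periodic part to all $l\in\ZZ$.
\end{proof}

\subsection{Elements close to the identity at one scale}

\begin{prop}\label{prop:flat}
There is a tight function $\eta$ with the following property. If $h\in H_c$ and $(h-1)Z_l\subset Z_{l+2m}$ for some $l$, then $(h-1)Z_l\subset Z_{l+2(m-\eta(m))}$ for all $l$.
\end{prop}

\begin{proof}
By \eqref{eq:compare} it suffices to prove the corresponding assertion for the filtration $Z^{(l)}$. Put
\[
\Gamma(l,r)=\{h\in H_c\mid(h-1)Z^{(l)}\subset Z^{(l+r)}\},\qquad\Gamma(r)=\bigcap_l\Gamma(l,r).
\]
These are normal subgroups of $H_c$, and $[\Gamma(r),A]\le\Gamma(r+1)$. Lemma~\ref{lem:ledge} applies to them, by Proposition~\ref{prop:growth}. By \eqref{eq:equi}, for fixed $h$ and $r$ the set of $l$ with $h\in\Gamma(l,r)$ is periodic. For $g\in A$ we have
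\[
(h-1)(g-1)=(g-1)(h-1)+([h,g]-1)gh.
\]
Hence if $[h,A]\subset\Gamma(r+2)$ and $h\in\Gamma(l,r+1)$, then $h\in\Gamma(l+1,r+1)$. By periodicity, $h\in\Gamma(r+1)$.

Let $1\le n\le m$, and suppose that $h\in\Gamma(l_0,m)\setminus\Gamma(m-n+1)$. Then $h\in\Gamma(r)\setminus\Gamma(r+1)$ for some $r\le m-n$. By the previous paragraph, some commutator $[h,g]$ lies in $\Gamma(r+1)\setminus\Gamma(r+2)$, and it still lies in $\Gamma(l_0,m)$. Repeating this, we may assume $r=m-n$. Now $h\in\Gamma(l,r+1)$ for $l_0\le l<l_0+n$. At the first $l\ge l_0$ where this fails, $h$ is an $n$-ledge of height $m-n$. By Lemma~\ref{lem:ledge}, the set of $m$ for which this can happen has upper density $O(1/n)$.
\end{proof}

\section{Structure of the congruence subgroups}\label{sec:cong}

For $m\ge1$ put
\[
W_m=\{w\in U^-\mid w.\infty\in K_m.\infty\}.
\]
This is a subgroup of $U_0^-$. If $K_m$ were the product of its intersections with $U^-$, $H$ and $U^+$, then $W_m$ would lie in $K_m$. We prove this inclusion up to a tight loss.

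\begin{prop}\label{prop:Iwahori}
There is a tight function $\nu$ such that $W_m\le K_{m-\nu(m)}$.
\end{prop}

\begin{proof}
Let $(\zeta_k)$ be the upper central series of $U^-$, and let $\nu_k(m)$ be the least $n\geq0$ with $W_m\cap\zeta_k\le K_{m-n}$. We have $\nu_0=0$. By Proposition~\ref{prop:nilp} it suffices to show that $\nu_{k+1}$ is tight if $\nu_k$ is.

Let $w\in W_m\cap\zeta_{k+1}$. Write $w=gp$ with $g\in K_m$ and $p\in G_\infty$. Then $p$ acts on $Z$ as an element $h\in H_c$.

\medskip\noindent
\emph{Step 1. There is a tight function $f$, independent of $w$ and $m$, with the following property. If $m'\le m$ and $(h-1)Z_l\subset Z_{l+2m'}$ for some $l$, then $w\in K_{m'-f(m')}$.}

Put $m_1=m'-\eta(m')$, and let $z\in Z$ with $v(z)\in\{0,2\}$. By Proposition~\ref{prop:flat}, $\cj wz\in zK_{m_1}$. Write $\mu_z=z'zz''$, so that $z''.\infty=z\inv.0$. Since $w$ fixes $0$, we get $wz''.\infty\in K_{m_1}z''.\infty$. Hence
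\[
w\inv z''^{-1}wz''\in W_{m_1-C}\cap\zeta_k\le K_{m_2},\qquad m_2=m_1-C-\nu_k(m_1-C).
\]
The same applies to $z'^{-1}$, which maps $\infty$ to $z.0$. So $w$ commutes with $\mu_z$ modulo $K_{m_2-C}$. Using both values of $v(z)$, we obtain $\gamma\in H$ with $\gamma.x_i=x_{i-4}$ such that $y=w\inv\cdot\cj\gamma w$ lies in $U^-\cap K_{m_3}$, where $m_3=m_2-C$. By Proposition~\ref{prop:rates}(i),
\[
w\inv\cdot\cj{\gamma^i}w=y\cdot\cj\gamma y\cdots\cj{\gamma^{i-1}}y\in K_{m_3-\beta(m_3)}
\]
for all $i\ge1$. As $\gamma$ contracts $U^-$, it follows that $w\in K_{m_3-\beta(m_3)}$. The total loss is a tight function of $m'$.

\medskip\noindent
\emph{Step 2. Suppose $w\in K_r$ with $n=m-r$ large. Put $i=\lfloor n/3\rfloor$ and $j=\lfloor\sigma i/4\rfloor$. Then $(h-1)Z_{4i-2j}\subset Z_{4i+2r}$.}

Choose $c\in Z^-$ with $v(c)=-2i$, and let $z\in Z_{4i-2j}$. Put $\xi=zc.\infty$ and $\xi'=(hz)c.\infty$. Let $(\cdot\mid\cdot)$ denote the Gromov product at $x_{2i}$, a vertex fixed by $c$, $z$ and $hz$.

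We apply Lemma~\ref{lem:disp} with the signs reversed. Since $-2j+\sigma(2i-2j)-C\ge0$ for large $n$, it gives $\xi=c'e.\infty$ with $c'\in Z^-_{-2i}$ and $e\in U_0^-$. So $w.\xi=c'e(e\inv we).\infty$, where $e\inv we\in K_r\cap U^-\le U^-_{2r}$. Thus
\[
(\xi\mid w.\xi)\ge2i+2r.
\]
On the other hand $pc=g\inv wc=g\inv cgp$, so
\[
w.\xi=g\,(hz)\,g\inv cg.\infty\in(hz)\,c\,K_{m-2i}.\infty.
\]
Here we used that $hz\in K_0$ and that $c$ moves $x_0$ by $4i$. Thus
\[
(\xi'\mid w.\xi)\ge2i+2(m-2i)\ge2i+2r.
\]
Finally, $hz-z$ fixes exactly the vertices of level at most $v(hz-z)$, and the level increases along $[x_{2i},c.\infty)$. So $(\xi\mid\xi')=v(hz-z)-2i$. The ultrametric inequality proves the claim.

\medskip\noindent
\emph{Step 3. The function $\nu_{k+1}$ is tight.}

Suppose that $n=\nu_{k+1}(m)$ is large. Put $r=m-n$ and choose $w\in K_r\setminus K_{r+1}$ as above. By Step~2, Step~1 applies to every $m'\le r+j$. Hence $f(m')\ge m'-r$ for $r\le m'\le r+j$.

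So there is a constant $\delta>0$ with the following property. Given $D$, if $n\ge n_0(D)$, then $[m-n,m]$ contains an interval of length at least $\delta n$ on which $f>D$. Assume $m\le R$, and let $I$ be the maximal interval in $\{m'\le R\mid f(m')>D\}$ containing that interval. Then $\min I\le m\le\max I+|I|/\delta$. Therefore
\[
\#\{m\le R\mid\nu_{k+1}(m)\ge n_0(D)\}\le(1+\delta\inv)\,\#\{m'\le R\mid f(m')>D\}.
\]
Since $f$ is tight, so is $\nu_{k+1}$.
\end{proof}

\begin{cor}\label{cor:sequence}
There is an increasing sequence $(n_k)$ such that $k!$ divides $n_k$ and $W_{n_k-k}\le K_{n_k+k}(n_k)$.
\end{cor}

\begin{proof}
Fix $k$. By Propositions~\ref{prop:Iwahori} and~\ref{prop:rates}(ii), there is a tight function $f$ such that $W_{n-k}\le K_{n+k}(l)$ for all $l\ge f(n)$. The set of $n$ with $f(n)\le n$ has density one, so it contains arbitrarily large multiples of $k!$.
\end{proof}

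\section{Central subgroups and Jordan algebras}

In this section $n$ runs through the sequence $(n_k)$. We write $\eps$ for the map induced by $\alpha^n$ on $Z^+$ and by $\alpha^{-n}$ on $Z^-$. The symbols $O(\eps)$ and $o(\eps)$ denote elements of norm $O(4^{-n})$ and $o(4^{-n})$.

Let $A'$ be an open subgroup of $H_c$ that is normal in $N$. For large $k$, the element $\alpha^n$ is central in $H/A'$ and is inverted by the other elements of $N/A'$. So \eqref{eq:equi} gives
\begin{equation}\label{eq:rec}
Q(x)\eps c=\eps Q(x)c+o(\eps),
\end{equation}
uniformly for $x$ and $c$ in compact sets. For $z,y\in Z^\pm$ put $Q(z,y)=Q(z+y)-Q(z)-Q(y)$.

\subsection{The map $Q$ is quadratic}

\begin{prop}\label{prop:quad}
\begin{enumerate}[\rm(i)]
\item For all $x\in U^+$ and $z,y\in Z$,
\[
Q(xzy)-Q(xz)-Q(xy)+Q(x)=Q(z,y).
\]
In particular $Q(z,y)$ is biadditive.
\item Given $z\in Z^+$ and $c\in Z^-$, there are elements $h=h_n\in H_c$ such that $h'=\cj{\alpha^n}h$ and $h$ satisfy
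\[
hy=y+\eps Q(z,y)c+o(\eps),\qquad h'^{-1}d=d+\eps Q(c,d)z+o(\eps),
\]
uniformly for $y\in Z^+$ and $d\in Z^-$ in compact sets.
\end{enumerate}
\end{prop}

\begin{proof}
For large $n$ write $(\eps c)z=uhw$ with $u\in U^+$, $h\in H$ and $w\in U^-$. Then $h\to1$. Put $e=w(\eps c)\inv$. Since $w\inv.\infty=z\inv(\eps c)\inv.\infty$, we have
\[
\cj{\alpha^n}{e\inv}.\infty=c\,(\eps z)\inv c\inv.\infty\in K_{n-k}.\infty
\]
for large $k$. Corollary~\ref{cor:sequence} yields $e\in K_{n+k}$.

Now apply both sides of $(\eps c)z=uhe(\eps c)$ to $x.0$, where $x$ lies in a compact subset of $U^+$. By Lemma~\ref{lem:disp} we obtain $zx\delta_1=u\cdot\cj hx\cdot\cj h{\delta_2}$, where
\[
\delta_1=(Q(zx)\eps c)\cdot o(\eps),\qquad\delta_2=(Q(x)\eps c)\cdot o(\eps).
\]
Using $\|h-1\|\to0$, the centrality of $Z$ and \eqref{eq:rec}, we deduce
\[
x\inv z\inv u\cdot\cj hx=\bigl(\eps(Q(xz)-Q(x))c\bigr)\cdot o(\eps).
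\]
Replacing $x$ by $xy$ multiplies the left side by the central element $(h-1)y$. Hence
\[
(h-1)y=\eps\bigl(Q(xzy)-Q(xz)-Q(xy)+Q(x)\bigr)c+o(\eps).
\]
The left side does not depend on $x$. This proves (i) and the first formula in (ii).

Inverting our factorisation and conjugating by $\alpha^n$ shows that $h'^{-1}$ is the $H$-component of $(\eps z)\inv c\inv$ in $U^-HU^+$. So the second formula follows from the first, with the signs reversed and the pair $(-c,-z)$ in place of $(z,c)$.
\end{proof}

\subsection{First order expansions}

\begin{lem}\label{lem:Lip}
We have $\|Q(z,y)\|\le C|z||y|$ for all $z,y\in Z^\pm$.
\end{lem}

\begin{proof}
Transport the filtration of Lemma~\ref{lem:filtration} to $Z^-$ by a reflection in $x_0$. Let $f(i,j)$ be the largest $r$ such that every operator in $Q(Z^{(i)},Z^{(j)})$ raises the filtration by $r$. For $h\in A$, equation \eqref{eq:Q} gives
\[
Q(z,(h-1)y)=\bigl(hQ(z,y)h\inv-Q(z,y)\bigr)-Q((h-1)z,hy).
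\]
Hence $f(i,j+1)\ge\min\{f(i,j)+1,\,f(i+1,j)\}$. If $j-i\in\{0,1\}$, then $f(i,j)\ge i+j-C$ by \eqref{eq:compare}, because $\|Q(z,y)\|\le\max(|z|,|y|)^2$. By induction on $j-i$ this bound holds for all $j\ge i$, with the same constant. We conclude by symmetry and \eqref{eq:compare}.
\end{proof}

\begin{lem}\label{lem:uniform}
Let $H_c$ act on $Z^+$ or on $Z^-$.
\begin{enumerate}[\rm(i)]
\item $\|h-1\|\le C\sup_{|z|\le1}|(h-1)z|$ for all $h\in H_c$.
\item $\|\eps\inv h\eps-h\|\le o(1)\,\|h-1\|$, uniformly in $h\in H_c$.
\item $Q(x,\eps y)c=\eps Q(x,y)c+o(\eps)$ for fixed $x,y\in Z^\pm$ and $c\in Z^\mp$.
\end{enumerate}
\end{lem}

\begin{proof}
We work with $Z=Z^+$.

(i) Let $\rho$ be the supremum. Pick $y,z\in Z$ with $v(y)=0$ and $v(z)=2$. The map $\gamma=Q(z)Q(y)\inv$ raises all valuations by $4$. We have $h\gamma h\inv=Q(hz)Q(hy)\inv$, so $\|[h,\gamma]-1\|\le C\rho$ by Lemma~\ref{lem:Lip}. By the ultrametric inequality, $\|[h,\gamma^j]-1\|\le C\rho$ for all $j\in\ZZ$. Every non-zero element of $Z$ lies in some $\gamma^j(Z_0\setminus Z_4)$, and (i) follows.

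(ii) Let $\Gamma_r=\{h\in H_c\mid\|h-1\|\le2^{-r}\}$. By (i), the class of $h\in\Gamma_r$ modulo $\Gamma_{r+L}$ is determined by the homomorphism $Z_0/Z_{L+C}\to Z_r/Z_{r+L+C}$ induced by $h-1$. So the order of $\Gamma_r/\Gamma_{r+L}$ is bounded independently of $r$. Hence, for large $k$, the element $\alpha^n$ centralises all these quotients.

(iii) Let $\eps'$ be a second parameter running through the same sequence. Proposition~\ref{prop:quad}(ii) gives $h$ with $(h-1)y=\eps'Q(x,y)c+o(\eps')$ for every fixed $y$. By (i), $\|h-1\|=O(\eps')$. By (ii), the norm of $\eps'^{-1}\bigl((h-1)\eps y-\eps(h-1)y\bigr)$ is $o(\eps)$, uniformly in $\eps'$. Now let $\eps'\to0$ with $\eps$ fixed.
\end{proof}

For $z\in Z^\pm$ and $c\in Z^\mp$ define $L(z,c)y=Q(z,y)c$.

\begin{cor}\label{cor:derivation}
For $x,z\in Z^+$ and $c\in Z^-$,
\begin{equation}\label{eq:der}
L(z,c)Q(x)+Q(x)L(c,z)=Q(x,L(z,c)x).
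\end{equation}
\end{cor}

\begin{proof}
Take $h$ and $h'$ from Proposition~\ref{prop:quad}(ii). By Lemma~\ref{lem:uniform}(i) and (ii), the elements $h\inv$ and $h'^{-1}$ agree on $Z^-$ up to an operator of norm $o(\eps)$. Expand $Q(hx)d=hQ(x)h\inv d$, using \eqref{eq:rec} and Lemmas~\ref{lem:Lip} and~\ref{lem:uniform}(iii). The terms of order $\eps$ give \eqref{eq:der} applied to $d$.
\end{proof}

\subsection{The Jordan identities}

A totally disconnected contraction group is the direct product of its torsion subgroup and of finitely many $p$-adic analytic groups \cite[Theorem~B]{GW1}. By minimality, $Z$ is therefore either a finite-dimensional $\QQ_p$-vector space or a group of exponent $p$, for some prime $p$. In this subsection we assume the latter.

\begin{lem}\label{lem:even}
We have $Q(-z)=Q(z)$ for all $z\in Z^\pm$.
\end{lem}

\begin{proof}
We may assume that $p$ is odd. Write $Q=Q_0+q$, where $Q_0(z)=\frac12Q(z,z)$ and $q$ is additive. Note that $\|q(z)\|\le|z|^2$. The part of the second identity in \eqref{eq:Q} that is odd in $c$ reads
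\[
q(Q(z)c)=Q(z)q(c)Q(-z).
\]
Replace $z$ by $z+\eps z$. The left side changes by $o(\eps)$, so the terms of order $\eps$ give
\[
Q_0(z)q(c)Q(-z)+Q(z)q(c)Q_0(z)=0.
\]
The part of this equation that is odd in $z$ is $q(z)q(c)Q_0(z)=Q_0(z)q(c)q(z)$. Hence $Q(z)q(c)Q(-z)$ is even in $z$, and so $q(q(z)c)=0$. The kernel of $q$ on $Z$ is closed and $H$-invariant, so it is $0$ or $Z$. In both cases $q=0$.
\end{proof}

For $0\ne e\in Z$ and $x\in U^+$ put $P_x=Q(x)Q(e)\inv$.

\begin{prop}\label{prop:Jordan}
The triple $(Z,P,e)$ is a quadratic Jordan division algebra over $\FF_p$.
\end{prop}

\begin{proof}
Identify $Z^-$ with $Z$ by $Q(e)$. By \eqref{eq:Q} and Lemma~\ref{lem:even}, the map $Q$ becomes $P$ on both $Z^+$ and $Z^-$. It is quadratic, $P_x$ is invertible for $x\ne0$, and
\[
P_e=1,\qquad P_{P_xy}=P_xP_yP_x.
\]
For division algebras the axioms need not be checked under scalar extension \cite{Gr}. So it remains to prove $L(x,y)P_x=P_xL(y,x)$.

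Write $\{x,y,z\}=L(x,y)z$, which is symmetric in $x$ and $z$, and put $x\circ y=\{x,y,e\}$. Then $e\circ y=2y$. Equation \eqref{eq:der} with $x=e$ gives
\begin{equation}\label{eq:J1}
\{z,c,w\}+\{c,z,w\}=(z\circ c)\circ w.
\end{equation}
Putting $z=e$, we get
\begin{equation}\label{eq:J2}
w\circ c+\{c,e,w\}=2\,c\circ w.
\end{equation}
Let $E=c\circ w-w\circ c$. Interchanging $c$ and $w$ in \eqref{eq:J2} and subtracting gives $3E=0$. The symmetry of the left side of \eqref{eq:J1} gives $E\circ y=0$ for all $y$. Then \eqref{eq:J2} with $(c,w)=(E,e)$ gives $2E=0$. So $E=0$.

This says that $Q(e,Q(e)d)c$ is symmetric in $c,d\in Z^-$. Since $e\ne0$ was arbitrary, we obtain $L(x,y)Q(x)=Q(x,Q(x)y)$ for all $x$ and $y$. Equation \eqref{eq:der} with $z=x$ and $c=y$ now gives $Q(x)L(y,x)=Q(x,Q(x)y)$ as well.
\end{proof}

\section{Linearity}

\subsection{A field of scalars}

Fix $e\in Z$ with $v(e)=0$. An additive automorphism of $Z$ is a \textbf{contracting similarity} if it raises all valuations by one and the same positive integer.

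\begin{prop}\label{prop:field}
The group $Z$ is a finite-dimensional vector space over a local field $k_0$, on which $H$ acts linearly. Some $t\in k_0$ acts as a contracting similarity.
\end{prop}

\begin{proof}
If $Z$ is a $\QQ_p$-vector space, take $k_0=\QQ_p$. Multiplication by $p$ permutes the finitely many classes of lattices of Lemma~\ref{lem:filtration}. So some power $t$ of $p$ maps $Z_0$ and $Z_1$ onto images of themselves under powers of $\alpha$. Comparing Haar measures shows that these two powers agree, and $t$ is a contracting similarity.

Now let $Z$ have exponent $p$. By Proposition~\ref{prop:Jordan} and \cite[Theorem~4.2]{DW}, the translations of $Z$ and the map $\iota\colon x\mapsto-x\inv$ define a Moufang set on $Z\cup\{\infty\}$ with abelian root groups. The stabiliser of $0$ and $\infty$ in its little projective group is $\Delta=\langle P_z\mid 0\ne z\in Z\rangle$. We have $|P_xy|=|x|^2|y|$, so the standard identity $P_xP_{x\inv-y\inv}P_y=P_{x-y}$ gives
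\[
|x\inv-y\inv|=|x-y|/(|x||y|).
\]
Hence $\iota$ extends to an automorphism of the convex hull $T_Z\subset T$ of $Z.0\cup\{\infty\}$. After suppressing vertices of valency two, we have a Moufang set at infinity of a thick locally finite tree, with closed abelian root groups. By \cite[Theorem~1.1]{CG}, its little projective group is then the image of the group of rational points of a rank one simple algebraic group over a local field, acting on its Bruhat--Tits tree. So $\Delta$ is the image of the centraliser of a maximal split torus. In particular the centre of $\Delta$ contains a contracting similarity $\gamma$.

By \eqref{eq:Q}, $H$ normalises $\Delta$. For $1\ne x\in U^+$, the operator $P_x$ is the action of $\mu_x\inv\mu_e\in H$. So the elements $\gamma_x=P_x\gamma P_x\inv$ are central in $\Delta$, and commute with one another. We use Dedekind's argument for the independence of characters. For non-zero $z,y\in Z$ with $|x|<|z|<|y|$, Proposition~\ref{prop:quad}(i) gives
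\[
P_x=P_{xz}+P_{xy}-P_{xzy}+(P_{z+y}-P_z-P_y).
\]
Apply successively the operations $S\mapsto S\gamma-\gamma'S$, for $\gamma'=\gamma_{xz},\gamma_{xy},\gamma_{xzy},\gamma$. This kills the right side and leaves
\[
(\gamma_x-\gamma_{xz})(\gamma_x-\gamma_{xy})(\gamma_x-\gamma_{xzy})(\gamma_x-\gamma)=0.
\]
As $|z|\to\infty$ we have $\mu_{xz}\inv\mu_z\to1$, by the continuity and equivariance of $\mu$ together with \eqref{eq:equi}. So $\gamma_{xz}\to\gamma$ in norm, and likewise for $\gamma_{xy}$ and $\gamma_{xzy}$. Hence $(\gamma_x-\gamma)^4=0$. Since $p^2\ge4$, the element $t=\gamma^{p^2}$ commutes with every $P_x$.

The elements $\mu_x\inv\mu_e$ generate the stabiliser of $0$ and $\infty$ in $G^+=\langle U^+,U^-\rangle$ \cite[Lemma~4.2.2]{DS}. This stabiliser is dense in $H$, because $G^+$ is dense in $G$ and $U^+HU^-$ is open. So $t$ commutes with $H$. Finally, $t$ makes $Z$ a finite-dimensional vector space over $k_0=\FF_p(\!(t)\!)$, see \cite[Lemma~4.6]{CDM}.
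\end{proof}

\subsection{A linear representation}\label{ss:rep}

\begin{prop}\label{prop:linear}
The group $G$ has a continuous faithful finite-dimensional linear representation over $k_0$.
\end{prop}

\begin{proof}
Transport the $k_0$-structure to $Z^-$ by the isometry $Q(e)$. Then conjugation by each $n\in N\setminus H$ is linear. For $c\in Z^-$ define $F_c\colon G\to Z$ by
\[
F_c(g)=n\inv cn\quad\text{if }g\in U^-nU^-\text{ with }n\in N\setminus H,\qquad F_c(g)=0\quad\text{if }g\in G_0.
\]
Then $F_c(uhw)=h\inv Q(u)c$ for $u\in U^+$, $h\in H$ and $w\in U^-$. So $F_c$ is continuous. The map $c\mapsto F_c$ is linear, and it is equivariant for the action of $G_0$ by left translation. Let $M$ be the span of all left translates of all $F_c$. Its elements are determined by their restrictions to $U^+$. We have $G=U^+G_0\cup\mu_eG_0$. So, to prove that $M$ is finite-dimensional, it suffices to bound the number $d$ of linearly independent maps on $U^+$ of the form
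\[
f_i(x)=Q(y_i\inv x)c_i.
\]

After applying a power of $\alpha$ and rescaling, we may assume that $y_i\in U_0^+$, that $c_i\in Z_0^-$, and that the $f_i$ are independent on $U_0^+$. Let $\mathcal O$ be the ring of integers of $k_0$, and let $t$ raise valuations by $s$. By compactness there is $j_0$ such that, for every $j$, the map $\sum\lambda_if_i$ sends $U_0^+$ into $Z_{sj}$ only if all $\lambda_i$ lie in $t^{j-j_0}\mathcal O$. If $j=\lceil2m/s\rceil$, then $\sum t^j\mathcal Of_i\subset M_m$. So for every $m$, the group $M_m$ has at least $2^{d(2L/s-j_0-2)}$ elements modulo $Z_{2m+2L}$. Letting $L\to\infty$ in Lemma~\ref{lem:count}, we get $2^{2d/s}\le C$.

Thus $M$ is a finite-dimensional translation-invariant space of continuous functions, and it affords a continuous representation of $G$. This representation is non-trivial, hence faithful, as $G$ is topologically simple.
\end{proof}

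\subsection{Proofs of the main results}

We return to an arbitrary boundary-transitive group $G$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (i). By Proposition~\ref{prop:linear}, the monolith is linear over a local field. By \cite[Corollary~1.4]{CS}, a non-discrete, compactly generated, topologically simple, totally disconnected locally compact group that is linear over a local field is isomorphic to $\mathbf G(k)/Z(\mathbf G(k))$, where $k$ is a local field and $\mathbf G$ is absolutely simple, simply connected and isotropic. This group acts properly and cocompactly on the thick tree $T$. So $\mathbf G$ has rank one and $T$ is its Bruhat--Tits tree; see the proof of \cite[Proposition~3.8]{BCL}. Thus (iv) holds.

Assume (iv). By (F2) we may take $\alpha\in G^{(\infty)}$. Then $\con(\alpha)$ lies in $G^{(\infty)}$, and is the image of the unipotent radical of a minimal parabolic subgroup. It is closed and nilpotent, so (ii) and (iii) hold.

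By (F2), (iii) implies (i). If (ii) holds, then the centre of $\overline{\con(\alpha)}$ is a non-trivial closed normal subgroup of $G_\xi$. It acts freely on $\bd T\setminus\{\xi\}$, because it centralises a transitive group. So (ii) implies (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Moufang}]
A root group satisfies condition (i). Conversely, condition (iii) and (F2) show that $G$ is boundary-Moufang, with the contraction groups as its only system of root groups. They generate a non-trivial normal subgroup of $\mathbf G(k)/Z(\mathbf G(k))$, and this group is abstractly simple (see \cite[\S2.1]{CS}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Hua}]
If the stabiliser of two ends is discrete, then contraction groups are closed \cite[Lemma~6.2]{CDM}. By Theorem~\ref{thm:main} this stabiliser contains the image of a split torus $k^*$, which is not discrete.
\end{proof}

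\begin{proof}[Proof of Corollary~\ref{cor:lc}]
By \cite[Theorem~8.1]{CCMT}, in the form stated in the introduction of \cite{CDM}, either $G$ is an almost connected rank one simple Lie group, or it acts continuously, properly and faithfully on a locally finite tree, doubly transitively on the ends. In the second case, $\con(\alpha)\ne1$ implies that $\alpha$ is hyperbolic and that the tree has more than two ends. Theorem~\ref{thm:main} now applies.
\end{proof}

\end{document}
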